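\documentclass[journal,a4paper,oneside,onecolumn]{IEEEtran}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{df}{Definition}
\newtheorem{rem}{Remark}

\newcommand{\Ft}{\mathrm{GF}(3)}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\tN}{\widetilde{N}}
\newcommand{\tZ}{\widetilde{Z}}
\newcommand{\tl}{\widetilde{\ell}}
\newcommand{\e}{\varepsilon}
\newcommand{\fix}{\mathrm{fix}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\sr}{\mathsf{r}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\sff}{\mathsf{f}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\spp}{\mathsf{p}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\so}{\mathsf{o}}
\newcommand{\done}{\hfill$\blacksquare$}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}
\allowdisplaybreaks

\title{Universality of Two-Encoder Source Coding:\\
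Sparse Matrices and the Sections of Rate-Distortion Regions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper determines which sets occur as sections of the rate-distortion
region of two separately encoded memoryless sources with finite alphabets and
rational probabilities. Every section is closed, convex, bounded below and
upward closed, and it belongs to the class $\Pi^0_2$ of the arithmetical
hierarchy. We prove that every nonempty set with these properties is a section,
achieved by sparse matrices and maximum-likelihood decoding. For example,
Chaitin's constant is the optimal distortion of a finite source. Moreover, in
each dimension one fixed source exhibits all such sets, up to scaling and
translation. For this source, achievability is $\Pi^0_2$-complete, there is no
formula with finite auxiliary alphabets, and no computable function bounds the
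block length needed to approach the optimum. The main tool is a converse theorem
which forces every rate-optimal code to behave like a matrix with two nonzero
elements in each row.
\end{abstract}
\begin{IEEEkeywords}
Shannon theory, multiterminal source coding, hash property, sparse matrix,
single-letter characterization, arithmetical hierarchy, subgroup tests
\end{IEEEkeywords}

\section{Introduction}
This paper characterizes the sections of rate-distortion regions in source
coding with two encoders. Muramatsu and Miyake \cite{MM} derived the direct
parts of the Slepian-Wolf, Gel'fand-Pinsker, Wyner-Ziv and One-helps-one
theorems from one property of sparse matrices, the hash property, and proposed
to carry the method to further problems. Their three source coding problems
have a common generalization (Fig.~\ref{fig:two}), in which two encoders
describe correlated sources to a decoder that has to meet several distortion
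constraints \cite{Berger}\cite{Tung}\cite{WA}. A single-letter solution of this
problem has been sought since the 1970s.

We show that the solutions for individual finite sources are as varied as their
definition permits. We first realize an arbitrary $\Pi^0_2$ convex set by the
local statistics of finitely many permutations. We then construct sources whose
rate-optimal codes are governed by permutations, and whose distortions measure
those statistics. The hash property supplies the direct part.

\begin{figure}[b]
\begin{center}
\unitlength 0.55mm
\begin{picture}(190,36)(0,0)
\put(4,26){\makebox(0,0){$X$}}\put(10,26){\vector(1,0){12}}
\put(22,19){\framebox(16,14){$\varphi_X$}}\put(38,26){\vector(1,0){44}}
\put(60,31){\makebox(0,0){$R_X$}}
\put(4,7){\makebox(0,0){$Y$}}\put(10,7){\vector(1,0){12}}
\put(22,0){\framebox(16,14){$\varphi_Y$}}\put(38,7){\vector(1,0){44}}
\put(60,12){\makebox(0,0){$R_Y$}}
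\put(82,0){\framebox(16,33){$\psi$}}\put(98,16){\vector(1,0){12}}
\put(113,16){\makebox(0,0)[l]{$W$,\quad $E\rho_s(X,Y,W)\le D_s$}}
\end{picture}
\end{center}
\caption{Two-Encoder Source Coding}
\label{fig:two}
\end{figure}

Our results and their relation to earlier work are as follows.
\begin{itemize}
\item The nonempty sections are exactly the sets $K+\R_+^m$, where $K$ is a
nonempty compact convex $\Pi^0_2$ set (Theorem~\ref{thm:main}). The closest
result of this kind known to us is the characterization of the entropies of
multidimensional shifts of finite type by Hochman and Meyerovitch \cite{HM}.

\item For each $m$, one source has all these sets among its sections, up to
scaling and translation (Theorem~\ref{thm:universal}).

\item This fixed source has a noncomputable region and no computable
finite-length bound (Theorem~\ref{thm:fixed}). This bears on the question of
single-letterization raised in \cite{Korner}. Particular single-letter regions
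were shown to be suboptimal in \cite{KM}\cite{WKA}\cite{SP}, and recently for
broadcast channels in \cite{HLL}. Undecidability is known for network coding on
networks of unbounded size \cite{Li1}\cite{KY}, and for families of channels
with memory \cite{EP}\cite{Ag}\cite{BSP}. An undecidability theorem for a family
still allows each member to have a formula of its own.
Theorem~\ref{thm:fixed} excludes this. It is consistent with the first-order
formulas of Li \cite{Li2}, whose alphabets are unbounded. A fixed-size
undecidability theorem for quantum correlations appears in \cite{FMS}.

\item For a class of ternary sources we determine all distortions achievable at
an extremal rate pair (Theorem~\ref{thm:matching}). The code extends those of
K\"orner and Marton \cite{KM} and Ahlswede and Han \cite{AH}; see \cite{TW} for
recent work on their problem. The converse starts from an outer bound of the
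type studied by Nair and Wang \cite{NW} and analyzes the case of equality. It
uses random revelation of coordinates \cite{Mon}, maximal correlation
\cite{Wit}, and Fourier analysis on the cube \cite{Fri}\cite{FKN}.

\item Every compact convex $\Pi^0_2$ set is realized by permutations
(Theorem~\ref{thm:perm}). The deep input is the undecidability theorem of Bowen,
Chapman, Lubotzky and Vidick \cite{BCLV}\cite{BCV}, which builds on
$\mathrm{MIP}^*=\mathrm{RE}$ \cite{MIP}. We run infinitely many of their tests
under one finite set of rules. The simulation of machines by local rules
follows \cite{Rob}, and the representation of a real number by a frequency
follows \cite{HM}.
\end{itemize}

\section{Definitions and Notations}
Logarithms have base $2$, and $[n]\equiv\{1,\dots,n\}$. We write $\chi(\cdot)$
for an indicator, $x_+$ for $\max\{x,0\}$, and $\|\cdot\|$ for the $\ell_1$ norm
on distributions. A {\em sign} is a uniform random element of $\{\pm1\}$,
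regarded as a real number or as an element of $\Ft$ according to the context.
For $c\in\Ft$, let $u_c$ be the uniform distribution on $\Ft\setminus\{c\}$.
These three distributions are called {\em flat}.

A {\em system} consists of a rational distribution $\mu_{XY}$ on a finite set,
a finite reproduction alphabet, and rational-valued distortion measures
$\rho_s(x,y,w)$, $s\in[J]$. Negative values are allowed; adding constants makes
them nonnegative and translates the region. A {\em code} of length $n$ consists
of encoders $\varphi_X(X^n)\in\mathcal{M}_X$ and
$\varphi_Y(Y^n)\in\mathcal{M}_Y$ and a decoder that maps the two messages to
$W^n$, where $(X^n,Y^n)$ is i.i.d. Its {\em performance} is the vector
\[
 \Big(\tfrac1n\log|\mathcal{M}_X|,\ \tfrac1n\log|\mathcal{M}_Y|,\
 \big(\tfrac1n\textstyle\sum_{t}E\rho_s(X_t,Y_t,W_t)\big)_{s\in[J]}\Big).
\]
The {\em region} $\cR$ is the closure of the set of vectors that dominate the
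performance of some code. It is convex by time sharing. An $m$-dimensional
{\em section} is obtained by fixing all but the last $m$ coordinates at
computable real numbers, where $m\le J$.

A set of finite objects is $\Pi^0_2$ if it has the form
$\{x:\forall j\,\exists k\ P(x,j,k)\}$ with $P$ decidable. This class is closed
under universal quantification and under bounded existential quantification. A
compact set $K\subset\R^m$ is called $\Pi^0_2$ if the set of closed rational
boxes that meet $K$ is $\Pi^0_2$.

We use the hash property in the following form.
\begin{lem}[{\cite[Theorems 2 and 3]{MM}}]\label{lem:hash}
Let $(U,V)$ be a memoryless pair with finite alphabets, where $U$ takes values in
a finite field, and let $\delta>0$. For all large $n$ there is a sparse matrix
$A$ of rate at most $H(U|V)+\delta$ such that maximum-likelihood decoding
recovers $U^n$ from $(AU^n,V^n)$ with error probability at most $\delta$.
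\end{lem}

\section{Convex Sets Presented by Permutations}
This section contains the combinatorial half of the argument. Its statements are
proved in Section~\ref{sec:proof-perm}.

A {\em structure} is a nonempty finite set equipped with a prescribed finite list
of partial injections, and with labels from a prescribed finite set. A
{\em local formula} is a Boolean combination of statements about a point $x$ of
the forms ``$wx$ is defined'', ``$wx=w'x$'' and ``$wx$ has label $c$''. Here $w$
and $w'$ are words in the injections and their inverses, and a statement with an
undefined term is false. The {\em density} of a formula is the fraction of points
that satisfy it.

Let $\tau=(\tau_g)$ be a finite tuple of permutations of a finite set. A
{\em triangle} is a triple $(f,g,h)$ of indices with $f\ne g$. Its {\em value} is
the fraction of points $x$ with $\tau_g\tau_fx=\tau_hx$. A {\em triangle
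functional} is a rational affine function of the values of triangles.

\begin{df}
Real functions $\Lambda_0,\dots,\Lambda_m$ of a structure, or of a tuple of
permutations, {\em present} a set $K\subset\R^m$ if $\Lambda_0\ge0$ and $K$ is the
set of all limits of $(\Lambda_1,\dots,\Lambda_m)$ along sequences on which
$\Lambda_0\to0$.
\end{df}

A {\em test} is a Boolean combination of statements ``$wx=x$'', where the $w$ are
words in finitely many permutations. It has {\em value one} if, for every
$\eta>0$, it holds at a fraction at least $1-\eta$ of the points for some
permutations of some finite set.

\begin{lem}[\cite{BCLV}\cite{BCV}]\label{lem:BCLV}
There is an algorithm that maps a Turing machine to a test which has value one if
and only if the machine halts.
\end{lem}
This is the reduction from the halting problem to the sofic value in \cite{BCLV},
which rests on the main theorem of \cite{BCV}. Our test is the conjunction of the
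challenges of positive probability in their subgroup test.

\begin{lem}\label{lem:boards}
If $K\subset[0,1]^m$ is a nonempty compact convex $\Pi^0_2$ set, then $K/6$ is
presented by densities of local formulas.
\end{lem}

\begin{lem}\label{lem:triangles}
A set presented by densities of local formulas is presented by triangle
functionals.
\end{lem}

A rational scaling and translation now gives the following theorem.
\begin{thm}\label{thm:perm}
Every nonempty compact convex $\Pi^0_2$ subset of $\R^m$ is presented by triangle
functionals.
\end{thm}

\section{Sources Whose Optimal Codes Are Matchings}
\label{sec:source}
\subsection{Construction of the source}
The source has the following parameters.
\begin{itemize}
\item An integer $d$, and $L\ge1$ pairs $(j_i,k_i)$ formed from $2L$ distinct
elements of $[d]$.
\item A power $v$ of $1/2$ with $Lv\le1/8$.
\item A random vector $q\in[\frac12-\frac1{1000},\frac12-\frac1{2000}]^d$ with
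finitely many rational values and rational probabilities.
\end{itemize}
A letter has $2d$ {\em ports}: one {\em head} and one {\em tail} of each
{\em type} $j\in[d]$. Let $X$ be uniform on $\Ft^{2d}$, with one coordinate for
each port. A {\em link state} $\ell$ equals each $i\in[L]$ with probability $v$,
and equals $0$ otherwise. If $\ell=i\neq0$, head $j_i$ and tail $k_i$ are
{\em linked}. All other ports are {\em free}.

We define a noise vector $N\in\Ft^{2d}$. Draw $\ell$ and $q$ independently. Given
$q$, put each head $j$ into a set $O$ independently with probability $q_j$. Then
make the following choices independently.
\begin{enumerate}
\item Each free tail receives a sign.
\item The two linked ports, if any, receive one common uniform element of $\Ft$.
\item A free head receives $0$ if it is in $O$, and a uniform element of $\Ft$
otherwise.
\end{enumerate}
A second noise vector $\tN$, with its own link state $\tl$, is generated in the
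same way, except that every free head receives a sign. The variables $X$,
$(N,\ell,O)$ and $(\tN,\tl)$ are independent. Let
\[
 S\equiv(\ell,O,\tl),\qquad Y\equiv(X+\tN,\,N,\,S),\qquad F\equiv(X+N,\,\tN,\,S).
\]
The encoders observe $X$ and $Y$. Each of $X,Y,F$ is a function of the other two.
We consider the rate pair
\[
 R_X^*\equiv H(X|Y),\qquad R_Y^*\equiv H(Y)-\Delta,\qquad
 \Delta\equiv E\sum_{\text{free heads }j}\big[\tfrac12-q_j\big].
\]

A {\em probe} is a set $U$ of one or two tail types. A reproduction letter consists
of an estimate of $F$ and a value $W_U\in\{\pm1\}$ for each probe. Let $\rho_F$ be
the Hamming distortion of the estimate of $F$. For nonnegative rational weights
$c=(c_U)$, let
\[
 \rho_c\equiv2\sum_Uc_U\,\chi\Big(\text{the tails in $U$ are free, and }
 W_U\neq\prod_{b\in U}N_b\Big).
\]

\subsection{Matchings}
In a block of $n$ letters, ports are written $(t,j)$ with $t\in[n]$. We use $a$ for
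heads and $b$ for tails. A {\em matching} is a bijection $\pi$ from the $nd$ heads
to the $nd$ tails. Given the link states $\ell=(\ell_t)$, join each $a$ to
$\pi(a)$ and join each pair of linked ports. The resulting graph consists of
cycles and of paths from a free head to a free tail. Let $\pi_\ell(a)$ be the tail
at the end of the path of a free head $a$. We define
\[
 D_c(\pi)\equiv\frac1n\sum_{t,U}c_U
 \Pr\big(\text{the tails $(t,j)$, $j\in U$, are free, and }
 \pi_\ell^{-1}(t,j)\notin O\text{ for some }j\in U\big).
\]

\begin{thm}\label{thm:matching}
Consider the above source with distortion measures
$\rho_F,\rho_{c^0},\dots,\rho_{c^m}$. Then $(R_X^*,R_Y^*,0,D_0,\dots,D_m)\in\cR$ if
and only if for every $\delta>0$ there is a matching $\pi$, on some number of
letters, such that $D_{c^s}(\pi)\le D_s+\delta$ for all $s$.
\end{thm}

Sections~\ref{sec:proof-direct} and \ref{sec:proof-converse} contain the proof. The
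idea of the converse is as follows. At the rates $(R_X^*,R_Y^*)$, the decoder must
be able to exclude exactly one value of each free head outside $O$. The first
encoder could arrange this by quantization. However, the second encoder must be
able to predict the difference between the excluded value and the true value. This
forces that difference to be, up to sign, the noise at one free tail.

The next lemma, proved in Section~\ref{sec:proof-cost}, connects matchings with
permutations.
\begin{lem}\label{lem:cost}
Let triangle functionals $\Lambda_0,\dots,\Lambda_m$ present $K$. Then there are
parameters of the source, weights $c^0,\dots,c^m$, and rational numbers $\lambda>0$
and $A_0,\dots,A_m$ with the following properties. Every matching satisfies
$D_{c^0}(\pi)\ge A_0$. The limits of $(D_{c^s}(\pi))_{s\in[m]}$ along sequences with
$D_{c^0}(\pi)\to A_0$ form the set $(A_1,\dots,A_m)+\lambda K$.
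\end{lem}

\section{Coding Theorems}
The following three theorems are proved in Section~\ref{sec:proof-main}.

\subsection{Characterization of sections}
\begin{thm}\label{thm:main}
A nonempty subset of $\R^m$ is a section of the region of some system if and only
if it equals $K+\R_+^m$ for a compact convex $\Pi^0_2$ set $K$. In that case $m+2$
distortion measures suffice, and the section is achieved by codes built from
lossless compression, sparse matrices and maximum-likelihood decoding.
\end{thm}

\begin{rem}
Take $m=1$. A real number $D$ is the least achievable value of one distortion, at
computable values of the other coordinates, if and only if the rationals $r\ge D$
form a $\Pi^0_2$ set. Chaitin's halting probability is such a number.
\end{rem}

\subsection{A universal source}
For $e\ge1$, let $z_e\equiv(-2^{-e},4^{-e})$.
\begin{thm}\label{thm:universal}
For each $m\ge1$ there are a system with $m+4$ distortion measures and a computable
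vector $z^*\in\R^4$ with the following property. For every nonempty compact convex
$\Pi^0_2$ set $K\subset[0,1]^m$ there is an $e$ such that
\[
 \{y\in\R^m:(z^*,z_e,y)\in\cR\}=2^{-e}K+\R_+^m .
\]
\end{thm}

\begin{rem}
A compact set that is the closure of a recursively enumerable set of rational
points is $\Pi^0_2$. This covers capacity regions given by multi-letter formulas.
Thus one source with $m=2$ displays, after reflection, scaling and translation, the
private-message capacity region of every two-user broadcast or interference channel
with finite alphabets and rational probabilities.
\end{rem}

\subsection{Consequences for one fixed source}
Let $n(k)$ be the least integer such that, for every $z\in\cR$, some code of length
at most $n(k)$ has performance at most $z+1/k$ in every coordinate. It is finite by
compactness.

\begin{thm}\label{thm:fixed}
The system of Theorem~\ref{thm:universal} can be chosen so that
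\begin{enumerate}
\item the set $\{e:(z^*,z_e,1,\dots,1)\in\cR\}$ is $\Pi^0_2$-complete;
\item the rational points outside $\cR$ are not recursively enumerable;
\item no computable function is an upper bound for $n(k)$.
\end{enumerate}
\end{thm}

\begin{rem}
Consider a region defined by auxiliary variables on fixed finite alphabets and by
finitely many nonstrict linear inequalities, with computable coefficients, among
rates, distortions and entropies. By compactness, the rational points outside it
are recursively enumerable. Hence no such formula describes this source, however
many letters or auxiliary variables it uses.
\end{rem}

\section{Proof of Lemmas and Theorems}
\subsection{Proof of Lemmas \ref{lem:boards} and \ref{lem:triangles}}
\label{sec:proof-perm}

{\it Proof of Lemma \ref{lem:boards}:}
A {\em digit} is an element of $\{0,1\}^m$. A sequence $y=(y_1,y_2,\dots)$ of digits
represents the point $\sum_k2^{-k}y_k$. This point lies in $K$ exactly when the closed
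dyadic cube of every prefix meets $K$. Write the condition on a prefix as
$\forall j\,\exists k\,P$. Given the prefix of length $i$, form a machine that searches
for the witnesses $k$ for all its prefixes and all $j\le i$. Let $T_i(y)$ be the test
that Lemma~\ref{lem:BCLV} assigns to this machine. Then $y$ represents a point of $K$
if and only if all $T_i(y)$ have value one. We put the tests in conjunctive normal form,
and let them use disjoint sets of permutations from a list $\tau_1,\tau_2,\dots$.

There is a one-tape machine, with $y$ on a read-only track, which spells out all
clauses of $T_1(y),T_2(y),\dots$ by entering states called {\em instructions}. The
instructions refer to a pointer, initially at a base point, and to a flag, initially $0$.
\begin{itemize}
\item {\em Apply}$^\pm$: move the pointer by $\tau_i^{\pm1}$, where $i$ is the scanned
tape position.
\item {\em Literal}$^\pm$: set the flag to $1$ if the pointer is (respectively, is not)
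at the base point. Then return the pointer to the base point.
\item {\em Close}: demand that the flag is $1$, and reset it to $0$.
\end{itemize}
The run depends on $y$ only. Its first $k$ configurations fit into a $k\times k$ array
and depend only on $y_1,\dots,y_k$.

Our structures have partial injections $\sr$ (right), $\su$ (up), $\sff$, $\sg$, $\spp$,
$\sa_0$, $\sa_1$ and $\so$. A point is either idle or a {\em cell}. A cell is labelled by
a digit, a diagonal bit, a tape symbol, a flag, and possibly a machine state. All maps
other than $\so$ go from cells to cells. A {\em corner} is a cell at which $\sr^{-1}$ and
$\su^{-1}$ are undefined. We impose the following local rules.
\begin{enumerate}
\item {\em Grid.} A step $\sr^{\pm1}$ does not change which of $\su,\su^{-1}$ are defined,
and vice versa. Horizontal and vertical steps commute. A cell $x$ is diagonal if and only
if it is a corner or $\sr^{-1}\su^{-1}x$ is diagonal. At a diagonal cell, $\sr$ is defined
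if and only if $\su$ is. The map $\su$ preserves digits.
\item {\em Computation.} The bottom row is the initial configuration, and each other row
follows from the row below it by one step of the machine.
\item {\em Permutations.} The maps $\sff$ and $\sg$ are defined at all cells, preserve
digits and diagonal bits, and agree at diagonal cells. The map $\sff$ commutes with
$\sr^{\pm1}$, and $\sg$ commutes with $\su^{\pm1}$, where one side is defined exactly when
the other is.
\item {\em Pointer.} At a corner, $\spp x=x$ and the flag is $0$. Suppose that $x$ carries
the machine state and that the next scanned cell $x'=wx$ exists, where
$w\in\{\su,\sr\su,\sr^{-1}\su\}$. Then $\spp x'$ equals $w\sg^{\pm1}\spp x$ for
Apply$^\pm$, equals $x'$ for Literal$^\pm$, and equals $w\spp x$ otherwise. The flag is
passed on and checked according to the instruction, with ``$\spp x=x$'' meaning that the
pointer is at the base point.
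\item {\em Parents.} At a corner exactly one of $\sa_0,\sa_1$ is defined. These maps and
their inverses take corners to corners. A corner at which $\sr$ is defined is in the range
of both. Wherever $\sa_ix$ is defined, it has the digit of $x$, and $\sr\sa_ix$ is defined.
The latter equals $\sa_i\sr x$ if $\sr x$ is defined, and is the end of its row otherwise.
\item {\em Normalization.} The map $\so$ is defined everywhere. Exactly one of
$x,\so x,\dots,\so^{11}x$ is a corner at which $\sr$ is undefined.
\end{enumerate}
A {\em defect} is a point that violates a rule. Let $\Lambda_0$ be the density of defects.
For $s\in[m]$, let $\Lambda_s$ be the density of diagonal cells at which $\sr$ is undefined
and the $s$-th bit of the digit is $1$.

Suppose first that $\Lambda_0\to0$ along structures of size $n$. For each fixed radius, only
$o(n)$ points are within that radius of a defect. By rule 1, apart from $o(n)$ exceptions, a
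corner whose row has $k$ cells spans a $k\times k$ {\em board}. Pass to a subsequence along
which, for every finite digit string $w$, the number of boards with bottom row $w$ is
$[\beta(w)+o(1)]n$. Rule 6 gives $\sum_{|w|=1}\beta(w)=1/12$. By rule 5, each board has one
parent with one more digit, and each board of size at least $2$ has two children. Hence
$\beta(w)=2\sum_{y}\beta(wy)$, where $y$ runs over digits. Therefore the numbers
$6\cdot2^{|w|}\beta(w)$ are the cylinder probabilities of a distribution $\nu$ on sequences.

Rows are disjoint, so at most $n/k$ cells end a row longer than $k$. A diagonal cell that
ends a shorter row, and is far from defects, is the top right cell of a board. It follows
that
\[
 (\Lambda_s)_{s\in[m]}\to\frac16E_\nu\sum_k2^{-k}y_k .
\]

By convexity it remains to show that each $T_i(y)$ has value one for $y$ in the support of
$\nu$. Choose $k$ such that the machine closes all clauses of $T_i(y)$ before time $k$. Let
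$\Omega$ be the set of boards with bottom row $y_1\cdots y_k$. Its size is at least a
constant times $n$. Away from defects, $\sff$ maps row $j$ of a board $B\in\Omega$ onto a
row with the same digits and with its diagonal cell at position $j$. By rule 1, this is row
$j$ of a board $\tau_jB\in\Omega$. Then $\sg$ maps column $j$ of $B$ onto column $j$ of
$\tau_jB$. The maps $\tau_j$ are injective and are defined at all but $o(n)$ boards. Extend
them to permutations of $\Omega$. By rules 2 and 4, they satisfy $T_i(y)$ at all but $o(n)$
boards, as required.

Conversely, let $y$ represent a point of $K$, and fix $k_0$ and $\eta>0$. Taking a product
of finite actions, we find permutations of a set $\Omega$ that satisfy all clauses closed
before time $k_0$ at a fraction at least $1-\eta$ of the points. For each $k\le k_0$, take
$2^{k_0-k}$ families of $k\times k$ boards with bottom row $y_1\cdots y_k$, each family
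indexed by $\Omega$. Let $\sff$ act on row $j$, and $\sg$ on column $j$, by $\tau_j$. Define
$\spp$ at the scanned cells by rule 4. It is injective, because it applies the same word to
all boards of a family. Assign parents two to one. If there are $n_1$ boards of size $1$,
the number of cells is at most $n_1\sum_kk^22^{1-k}=12n_1$. Add idle points to reach $12n_1$
points, and define $\so$ by cycles of length $12$. Defects occur only at the corners of the
largest boards and at failed Close instructions. Letting $k_0\to\infty$ and $\eta\to0$ gives
$\Lambda_0\to0$ and the required limit. \done

\medskip
{\it Proof of Lemma \ref{lem:triangles}:}
Encode a partial injection by a permutation and a label for its domain, and encode labels by
subsets. After taking two disjoint copies of the structure, each subset is the fixed-point set
of a permutation. Conversely, every tuple of permutations decodes to a structure. Each of our
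formulas then depends only on the {\em pattern} $\{w\in\mathcal{W}:wx=x\}$ of $x$, for a finite
set $\mathcal{W}$ of words.

Let $\fix(w)$ be the fraction of points fixed by $w$. Introduce a new permutation $Q_P$ for
each $P\subset\mathcal{W}$, and put
\begin{align*}
 E_0&\equiv\sum_{P\ne P'}\fix(Q_P^{-1}Q_{P'})+\sum_P\sum_{w\notin P}\fix(Q_P^{-1}w),\\
 E_1&\equiv E_0+\Big[1+E_0-\sum_P\fix(Q_P)\Big]
 +\sum_{w\in\mathcal{W}}\Big[1+E_0-\fix(w)-\sum_{P\not\ni w}\fix(Q_P)\Big].
\end{align*}
The quantity $E_0$ bounds the total density of the pairwise overlaps of the fixed sets in each
bracket. By Bonferroni's inequality, each bracket bounds the density of points outside its
fixed sets. Thus all but a fraction $E_1$ of the points are fixed by exactly one $Q_P$, and this
$P$ is their pattern. Hence $\fix(Q_P)$ is within $E_1$ of the density of the pattern $P$.

Any given pattern densities can be attained with $E_1=0$. Indeed, take the product with a large
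cyclic group, on which the old permutations act trivially. Let $Q_P$ fix the points of pattern
$P$ and shift the new coordinate by $\iota(P)$ elsewhere, where the $\iota(P)$ are distinct and
nonzero. We may therefore replace pattern densities by the numbers $\fix(Q_P)$ and add $E_1$ to
$\Lambda_0$. This does not change the presented set.

Finally, for each word $w=s_k\cdots s_1$ that now occurs, introduce new permutations
$p_0,\dots,p_{k-1}$ and put $p_k\equiv p_0$. The fraction $T_i$ of points at which $s_ip_{i-1}$
and $p_i$ agree is the value of a triangle; if $s_i$ is an inverse letter, move it to the other
side. We have $|T_k-\fix(w)|\le\sum_{i<k}[1-T_i]$, and the right side vanishes for a suitable
choice of the $p_i$. Replace $\fix(w)$ by $T_k$, and add a sufficiently large multiple of the
right side to $\Lambda_0$. \done

\subsection{Proof of Lemma \ref{lem:cost}}
\label{sec:proof-cost}
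List each triangle that occurs twice, once with $s_i=1$ and once with $s_i=-1$, where $i\in[L]$.
Writing $T_i$ for its value, we have $\Lambda_s=\text{const}-\sum_i\lambda_{si}s_iT_i$ with
$\lambda_{si}\ge0$. Take one type for each index $g$ of a permutation. For the $i$-th triangle
$(f,g,h)$, take three more types $j_i,k_i,l_i$, called {\em copies} of $f,g,h$ respectively. The
pairs $(j_i,k_i)$ are the links.

Call $\{k_i,l_i\}$ and $\{g,\text{a copy of }g\}$ {\em special pairs}, and give each of them an
independent sign. Fix a small rational $\theta>0$. Let $q_j$ be $\frac12-\frac3{4000}+\theta j$
plus $\theta$ times the sum of the signs of the special pairs containing $j$. In $q_{l_i}$ only,
the sign of $\{k_i,l_i\}$ is multiplied by $s_i$. The events that two distinct heads lie in $O$ are
then uncorrelated, unless the heads lie in one letter and form a special pair. In that case the
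covariance is $s_i\theta^2$ for $\{k_i,l_i\}$ and $\theta^2$ for the other special pairs.

Let $c^s_{\{j_i,l_i\}}\equiv\lambda_{si}$ for $0\le s\le m$. Let
$c^0_{\{g,\text{copy of }g\}}\equiv1$ and $c^0_{\{j\}}\equiv\omega j$, with a large integer
$\omega$. All other weights are zero. Call $\pi$ {\em regular} if it preserves types, so that
$\pi(\tau_jt,j)=(t,j)$ for permutations $\tau_j$ of $[n]$, and if $\tau_j=\tau_g$ for every copy $j$
of $g$.

Let $\pi$ be regular. The tail $(t,j_i)$ is joined to the free head $(\tau_ft,j_i)$ with probability
$1-v$, and to $(\tau_g\tau_ft,k_i)$ with probability $v$. A free tail $(t,j)$ of any other type is
joined to $(\tau_jt,j)$. The pairs $\{j_i,l_i\}$ and $\{f,k_i\}$ are not special, the latter because
$f\ne g$. Hence the probe $\{j_i,l_i\}$ contributes $\text{const}-v\theta^2s_iT_i$ per unit weight,
and the other probes contribute constants. Thus
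\begin{equation}\label{eq:regular}
 D_{c^s}(\pi)=A_s+v\theta^2\Lambda_s(\tau)\qquad\text{for regular }\pi,
\end{equation}
with rational $A_s$.

Let $\dist(\pi,\pi')$ be $1/n$ times the number of heads at which two matchings differ. Let $D^0$
denote $D_{c^0}$ evaluated with $v=0$. It has a constant value $A^0$ on regular matchings. If
$\eta n$ matched pairs have different types $j\ne j'$, the one-element probes contribute at least
$\omega\theta\eta/2$ more than for a type-preserving matching, because
$-2jj'=(j-j')^2-j^2-j'^2$. Rematching these pairs changes the contribution of the other probes by
$O(\eta)$, uniformly in $\omega$. For a type-preserving matching, $D^0-A^0$ is $\theta^2$ times the
total disagreement between the copies and their originals. For large $\omega$ there is therefore an
$\alpha>0$ such that every $\pi$ has a regular $\pi'$ with
\[
 D^0(\pi)\ge D^0(\pi')+\alpha\,\dist(\pi,\pi').
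\]

The function $D_{c^0}-D^0$ is $O(v)$-Lipschitz. To see this, let $\mathcal{T}$ be the set of tails
matched differently by two matchings. A probe that meets $\mathcal{T}$ is affected by links with
probability at most $4v$. Any other probe distinguishes the two matchings only if one of its paths
passes through a linked tail in $\mathcal{T}$. The expected number of such paths is at most
$v|\mathcal{T}|$.

Fixing $v$ small and using (\ref{eq:regular}), we obtain
\[
 D_{c^0}(\pi)\ge A_0+v\theta^2\Lambda_0(\tau')+\tfrac\alpha2\dist(\pi,\pi'),
\]
where $\tau'$ belongs to $\pi'$. Since each $D_{c^s}$ is Lipschitz, this inequality and
(\ref{eq:regular}) prove the lemma with $\lambda=v\theta^2$. \done

\subsection{Proof of Theorem \ref{thm:matching}: direct part}
\label{sec:proof-direct}
Fix a matching $\pi$ on $n$ letters, and let the symbols $X,N,\dots$ denote blocks of $n$ letters.
Let $B$ be the matrix given by $Bx=(x_a-x_{\pi(a)})_a$.

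Condition on $(BN,S)$. The components of the graph of paths and cycles are independent. A cycle has
entropy $\log3$. The noise on a path is determined by the sign at its free tail. This sign is known if
the free head is in $O$, and is uniform otherwise. Given $(B\tN,S)$, a cycle again has entropy
$\log3$. A path has entropy $1$ if its two end signs agree, and $0$ otherwise. Hence
\[
 H(N|BN,S)-H(\tN|B\tN,S)=n\Delta .
\]

Treat a block as one symbol of an extension field of $\Ft$. Lemma~\ref{lem:hash} gives a matrix $A_1$
for decoding $B\tN$ given $S$, and a matrix $A_2$ for decoding $\tN$ given $(B\tN,S)$. The first
encoder sends $A_1BX$ and $A_2X$. Its rate is arbitrarily close to $H(\tN|S)/n=R_X^*$. The second
encoder knows $V\equiv X+\tN+N$, which is independent of $(N,S)$. It sends $(S,V,BN)$ losslessly, and
it sends $A_2N$. Its rate is arbitrarily close to
\[
 \tfrac1n\big[H(Y)-H(N|BN,S)+H(\tN|B\tN,S)\big]=R_Y^* .
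\]

By linearity the decoder obtains $A_1B\tN$ and $A_2\tN$. It recovers $\tN$, and then $F$, with
arbitrarily small error probability. From $BN$ it also knows the noise at every free tail whose path
ends in $O$. It guesses the other signs arbitrarily. The distortion $\rho_c$ is then arbitrarily close
to $D_c(\pi)$. \done

\subsection{Proof of Theorem \ref{thm:matching}: converse part}
\label{sec:proof-converse}
Take a sequence of codes whose performance is at most $(R_X^*,R_Y^*,0,D_0,\dots,D_m)+o(1)$. Symbols
denote blocks of length $n$, and $o(n)$ means $n\cdot o(1)$ along the sequence. Constants may depend on
the source. Put
\[
 M\equiv\varphi_X(X),\quad M'\equiv\varphi_Y(Y),\quad Z\equiv(X+N,\ell,O),\quad\tZ\equiv(X+\tN,\tl).
\]
Sums over heads inside an expectation run over free heads.

\step{Step 1: Entropy bounds.}
Fano's inequality gives $H(F|M,M')=o(n)$. Hence $H(X|M,\tZ)=H(X|M,Y)=o(n)$, and
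$I(M;Y)=H(M)-H(X|Y)+H(X|M,Y)=o(n)$. Since $M'$, $N$ and $S$ are functions of $Y$, we get
\begin{equation}\label{eq:helper}
 I(N;M,F|M',S)\le I(Y;M)+H(F|M,M')=o(n).
\end{equation}
The bound on the sum rate gives
\[
 H(X,Y)-n\Delta+o(n)\ge H(M,M',F)=H(X,Y)-H(X|M,Z)+H(M'|M,F).
\]
Therefore
\begin{equation}\label{eq:sum}
 H(X|M,Z)-H(X|M,\tZ)\ge n\Delta+H(M'|M,F)-o(n).
\end{equation}

\step{Step 2: Posteriors of heads are flat.}
Let $\xi=(\xi_b)$ be independent signs with $\xi_b=N_b$ at free tails. For a set $Q$ of heads, the
{\em view} $\V(Q)$ consists of
\begin{itemize}
\item $M$, $\ell$ and $Q$;
\item $X_b+\xi_b$ for each free tail $b$, and $X_b-X_a$ for each linked pair $(a,b)$;
\item $X_a$ for each free head $a\in Q$.
\end{itemize}
The posterior of $X$ given $\V(O)$ is the same as that given $(M,Z)$.

Let $\gamma_0\equiv1/6000$ and $0\le\gamma\le3\gamma_0$. Let $O'$ contain each head with probability
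$\gamma$, independently of everything else, and put $Q\equiv O\cup O'$. Given $q$, the heads lie in $Q$
independently, with probabilities $\frac12-z_a$, where $0\le z_a\le1/1000$. Let $p_a$ be the posterior
of $X_a$ given $\V(Q\setminus a)$. Let $n_0$ be the expected number of free heads outside $O$.

We interpolate between this view and $(M,\tZ)$. For each free head independently, with probability $s$,
replace what the view shows of $X_a$ by $X_a$ plus a fresh sign. Let $p_a^s$ be the posterior of $X_a$ in
the resulting experiment, with its own observation omitted. Differentiating in $s$ changes one head at a
time, and gives
\begin{equation}\label{eq:interp}
 H(X|\V(Q))-H(X|M,\tZ)=n\Delta-\gamma n_0-\int_0^1E\sum_a\Psi_{z_a}(p_a^s)\,ds ,
\end{equation}
where $\Psi_z\ge0$ is defined in Lemma~\ref{lem:ternary}. Compare this at $\gamma=0$ with (\ref{eq:sum}).
We find that
\begin{equation}\label{eq:Mprime}
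 H(M'|M,F)=o(n),
\end{equation}
and that the integral at $\gamma=0$ is $o(n)$.

The function $k(\gamma)\equiv-\frac d{d\gamma}H(X|\V(Q))=E\sum_{a\notin O}H(p_a)$ is nonincreasing and is
$O(n)$. Subtracting (\ref{eq:interp}) at $3\gamma_0$ from (\ref{eq:interp}) at $0$ gives
$\int_0^{3\gamma_0}k\ge3\gamma_0n_0-o(n)$.

Now fix $\gamma>0$. In the interpolation that starts from $\V(O)$, some $s\le\gamma$ satisfies
$E\sum_a\min_cp_a^s(c)=o(n)$, by Lemma~\ref{lem:ternary}. Given $q$, that experiment can be simulated from
$\V(Q)$. Since the minimum is concave, $E\sum_a\min_cp_a(c)=o(n)$. In particular $k(\gamma)\le n_0+o(n)$.
Together with the lower bound on the integral, this gives $k(\gamma)=n_0+o(n)$ uniformly on
$[\gamma_0,2\gamma_0]$. A distribution on $\Ft$ with a vanishing coordinate has entropy at most $1$, with
equality only if it is flat. Hence, uniformly on this interval,
\begin{equation}\label{eq:flat}
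 E\sum_a\min_c\|p_a-u_c\|=o(n).
\end{equation}

\step{Step 3: Choice of $\gamma$.}
Let $\V^{-t}$ be the view without the states and observations of letter $t$, but with $M$. Let $N_{O'}$ be
the noise at the free heads in $O'$. Mutual information inside an expectation is evaluated for fixed
$\ell,O,O'$. Then
\begin{align*}
 -k'(\gamma)&=E\sum_{a,a'\notin O,\ a\ne a'}I(X_a;X_{a'}|\V(Q\setminus\{a,a'\})),\\
 -\tfrac d{d\gamma}H(X_t|\V^{-t}(Q))&=E\sum_{a\notin O,\ a\notin t}I(X_a;X_t|\V^{-t}(Q\setminus a)),\\
 \tfrac d{d\gamma}I(N_{O'};T'|T,O')&=E\sum_aI(N_a;T'|T,N_{O'\setminus a}).
\end{align*}
We use the last identity with $(T,T')=((M,F),M')$ and with $(T,T')=((M',S),(M,F))$. In both cases
$I(N;T'|T)=o(n)$, by (\ref{eq:Mprime}) and (\ref{eq:helper}).

A restriction $a\notin O$ or $a\notin Q$ can be removed from a sum whose terms do not depend on it. This
costs a factor $2$ per head, since given $q$ the restriction holds with probability at least $1/2$.
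Integrate the identities over $[\gamma_0,2\gamma_0]$ and apply Markov's inequality. We obtain a $\gamma$ in
this interval, fixed for each code from now on, such that
\begin{align}
 E\sum_{a\ne a'}I(X_a;X_{a'}|\V(Q\setminus\{a,a'\}))&=o(n),\label{eq:pair}\\
 E\sum_a\sum_{t\not\ni a}I(X_a;X_t|\V^{-t}(Q\setminus a))&=O(n),\label{eq:sens}\\
 E\sum_{a\notin Q}\big[\|\nu_a-\nu_a^+\|+\|\nu_a^--\nu_a^+\|\big]&=o(n).\label{eq:three}
\end{align}
Here $\nu_a$, $\nu_a^+$ and $\nu_a^-$ are the posteriors of $N_a$ given $(O',N_{O'})$ together with $(M,F)$,
$(M,M',F)$ and $(M',S)$, respectively. The last bound uses the inequalities of Pinsker and Cauchy-Schwarz.
For $a\notin Q$ we have $\nu_a(c)=p_a(X_a+N_a-c)$.

\step{Step 4: The error depends only on the noise of a few letters.}
For a free head define
\[
 e_a\equiv2\,[p_a(X_a-1)-p_a(X_a+1)],
\]
and put $e_a\equiv1$ for a linked head. If $p_a=u_{X_a\pm1}$, then $e_a=\pm1$. For free $a$, averaging over
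$X_a$ shows that
\begin{equation}\label{eq:mean}
 E[e_a|\V(Q\setminus a)]=0.
\end{equation}
By (\ref{eq:flat}), $\sum_aE\big||e_a|-1\big|=o(n)$.

The variable $e_a$ is a function of the independent variables $X,\xi,\ell,Q$. Let
$\overline e_a\equiv E[e_a|\xi,\ell]$. We claim that
\begin{equation}\label{eq:ebar}
 \sum_aE(e_a-\overline e_a)^2=o(n).
\end{equation}
It suffices to bound the conditional variances in $Q$ and in $X$ separately.

The set $Q$ is independent across letters, and each pattern within a letter has probability at least
$3^{-d}$. Apply the Efron-Stein inequality and change one head at a time. By Pinsker's inequality, the sum
of the variances in $Q$ is at most a constant times the left side of (\ref{eq:pair}).

Next let $a\notin Q$ be free. Then $e_a=2[\nu_a(N_a+1)-\nu_a(N_a-1)]$. Define $e_a^-$ by the same formula
with $\nu_a^-$. Given $(N,\ell,O,O')$, the variable $e_a$ is a function of $X$, while $e_a^-$ is a function
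of $\tZ$. The maximal correlation $\varrho$ between one letter of $X$ and one letter of $\tZ$ is less than
$1$, because any two inputs have a common output when $\tl=0$. Maximal correlation is the same for blocks
\cite{Wit}. So the conditional variance of $e_a$ in $X$ is at most $(1-\varrho^2)^{-1}$ times the
conditional mean of $(e_a-e_a^-)^2$. Now (\ref{eq:three}) proves (\ref{eq:ebar}).

Generate each $\ell_t$ from $\log(1/v)$ independent signs, so that $\overline e_a$ is a function on a uniform
cube. Let $g_a$ be $2\overline e_a$ clipped to $[-1,1]$. Let $G_a\equiv1$ if $g_a\ge0$, and $G_a\equiv-1$
otherwise. Then
\[
 \sum_a\Pr(|g_a|<1)=o(n),\qquad\sum_aE(e_a-G_a)^2=o(n).
\]
The posterior given $\V^{-t}$ does not depend on the cube variables of letter $t$. By Pinsker's inequality
and (\ref{eq:sens}), the total influences of the $g_a$ therefore sum to $O(n)$. We apply
Lemma~\ref{lem:junta}, after discarding a small fraction of the heads by Markov's inequality. For each
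$\e>0$ we obtain sets $J_a$ of letters, of size bounded along the sequence and containing the letter of $a$,
such that eventually
\begin{equation}\label{eq:junta}
 \sum_a\e_a\le\e n,\qquad \e_a\equiv E\,\Var(G_a|\text{cube variables of the letters in }J_a).
\end{equation}

\step{Step 5: For given links, the error is one noise sign.}
Let $J_a$ be any sets of letters of bounded size. Let $\xi^b$ denote $\xi$ with $\xi_b$ reversed. Say that a
free head $a$ {\em uses} a free tail $b$ if the letter of $b$ is in $J_a$ and
$G_a(\xi,\ell)\ne G_a(\xi^b,\ell)$. Let $\kappa_b$ be the number of heads that use $b$. We claim that
\begin{equation}\label{eq:count}
 E\sum_b(\kappa_b-1)_+=o(n).
\end{equation}

Consider the posterior of $(X_a,X_b)$ given $\V(Q\setminus a)$ with $X_b+\xi_b$ omitted. By (\ref{eq:flat})
and Lemma~\ref{lem:dichotomy}, it is within $o(1)$ of a neutral or a bijective law, apart from an expected
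$o(n)$ of the $O(n)$ pairs in question. In the neutral case, reversing $\xi_b$ changes $p_a$ by $o(1)$ on
average. Since $G_a$ is close to $e_a$, the bijective case holds for all but an expected $o(n)$ of the pairs
in which $a$ uses $b$.

Suppose that it holds for $(a,b)$ and $(a',b)$, where $a\neq a'$ are outside $Q$. Then, given $\V(Q)$, the
variables $X_a$ and $X_{a'}$ are nearly flat and nearly determine each other. Their mutual information under
this posterior exceeds $1/2$. By (\ref{eq:pair}), the expected number of heads $a$ having such an $a'$ is
$o(n)$. This proves (\ref{eq:count}) with only the heads outside $Q$ counted. Given $(\xi,\ell,q)$, each head
is outside $Q$ independently with probability at least $1/2$. If $B$ is binomial with parameters
$(\kappa,1/2)$, then $E(B-1)_+\ge(\kappa-1)_+/4$. So (\ref{eq:count}) follows.

Take the sets $J_a$ of (\ref{eq:junta}). For fixed $\ell$, expand $G_a$ in the Fourier basis of $\xi$. Let
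$w_0(a)$ and $w_1(a)$ be its weights on levels $0$ and $1$. Let $w_*(a)$ be its weight on sets that contain a
tail outside the letters of $J_a$. The expected number of tails used by $a$ is a sum of influences, and is
therefore at least
\[
 2-w_1(a)-2w_0(a)-2w_*(a).
\]
We have $E\sum_aw_0(a)=o(n)$ by (\ref{eq:mean}), and $E\sum_aw_*(a)\le\e n$. There are as many free tails as
free heads. Hence (\ref{eq:count}) gives $E\sum_a[1-w_1(a)]\le2\e n+o(n)$. Since $\e$ is arbitrary, the left
side is $o(n)$.

The theorem of Friedgut, Kalai and Naor \cite{FKN} states that a $\{\pm1\}$-valued function with level-one
weight $1-\delta$ agrees with some $\pm\xi_b$ outside a set of probability $O(\delta)$. Thus, for each $\ell$
and each free $a$, there are a free tail $\sigma_\ell(a)$ and $s_\ell(a)\in\{\pm1\}$ such that
\begin{equation}\label{eq:defect}
 E\sum_a\delta(a,\ell)=o(n),\qquad
 \delta(a,\ell)\equiv E\big[\|p_a-u_{X_a+s_\ell(a)\xi_{\sigma_\ell(a)}}\|\ \big|\ \ell\big].
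\end{equation}

\step{Step 6: The effect of one link.}
Let $\ell_t=0$, and let $\ell'$ be obtained by linking the head $a_0$ to the tail $b_0$ in letter $t$. Let $a$
be free under $\ell'$. There is an absolute constant $\eta_0>0$ such that the following rules hold whenever
$\delta(a,\ell)$ and $\delta(a,\ell')$ are at most $\eta_0$.
\begin{itemize}
\item[(L1)] If $\sigma_\ell(a)\ne b_0$, then $\sigma_{\ell'}(a)=\sigma_\ell(a)$.
\item[(L2)] If $\sigma_\ell(a)=b_0$, $\sigma_\ell(a_0)\ne b_0$ and $\delta(a_0,\ell)\le\eta_0$, then
$\sigma_{\ell'}(a)=\sigma_\ell(a_0)$.
\end{itemize}

In the proof, each assertion holds with probability tending to one as $\eta_0\to0$, uniformly over codes.
Condition on $a,a_0\notin Q$. This event has probability at least $1/4$ and is independent of $(X,\xi)$. The
two views have a common part $\mathcal{H}$. The view under $\ell$ adds $X_{b_0}+\xi_{b_0}$ to it, and the view
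under $\ell'$ adds $X_{b_0}-X_{a_0}$. If a function of the second view differs from $X_a$ with probability near
one, then it is the excluded value $X_a+s_{\ell'}(a)\xi_{\sigma_{\ell'}(a)}$. We identify $\sigma_{\ell'}(a)$ by
exhibiting such a function.

In case (L1), reversing $\xi_{b_0}$ hardly changes $p_a$. Apply Lemma~\ref{lem:dichotomy} to $(X_a,X_{b_0})$
given $\mathcal{H}$. The bijective alternative is excluded, so the law is nearly neutral. Therefore
$X_a+s_\ell(a)\xi_{\sigma_\ell(a)}$ can be computed from $\mathcal{H}$, which proves (L1).

In case (L2), the same argument shows that $X_{a_0}+s_\ell(a_0)\xi_{\sigma_\ell(a_0)}$ can be computed from
$\mathcal{H}$. For $a$, the bijective alternative holds. Every bijection of $\Ft$ is affine, so $\mathcal{H}$
determines a slope $s\in\{\pm1\}$ and the value of $X_a-sX_{b_0}$. The excluded value under $\ell$ is then
$X_a+s\xi_{b_0}$, so $s=s_\ell(a)$. Using $X_{b_0}-X_{a_0}$, we can now compute
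$X_a+s_\ell(a)s_\ell(a_0)\xi_{\sigma_\ell(a_0)}$. This proves (L2).

\step{Step 7: One matching describes all link states.}
Call $(a,\ell)$ {\em bad} if $a$ is free and $\delta(a,\ell)>\eta_0$, where we may assume $\eta_0\le1/100$. By
(\ref{eq:defect}), the expected number of bad heads is $o(n)$. If $a$ is free and not bad, then
$G_a=s_\ell(a)\xi_{\sigma_\ell(a)}$ with probability at least $1-2\eta_0$.

Fix $\e$ and the sets $J_a$ of (\ref{eq:junta}). For a head $a$, split $\ell$ into its inner part on $J_a$ and
its outer part. Call an outer part {\em clean} if no inner part makes $(a,\ell)$ bad. Each inner part has
probability at least $v^{|J_a|}$. So the probabilities of an unclean outer part sum to $o(n)$ over $a$. For a
clean outer part, let $b^*$ be the value of $\sigma_\ell(a)$ when the inner part is zero. Adding links one at a
time, (L1) shows that $\sigma_\ell(a)=b^*$ for every inner part that leaves $a$ and $b^*$ free.

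Suppose that two clean outer parts give different tails $b^*$. With probability at least $1-3v$, a common inner
part leaves $a$ and both tails free. The two values of $G_a$ then differ with probability at least $1/3$. Hence
two independent outer parts are clean and give different tails with probability $O(\e_a)$.

Let $\pi(a)$ be a tail $b$ that minimizes $\Pr(a\text{ and }b\text{ are free},\ \sigma_\ell(a)\ne b)$. These
minima sum to $O(\e n)+o(n)$ for every $\e$. Therefore
\begin{equation}\label{eq:base}
 \sum_a\Pr\big(a\text{ and }\pi(a)\text{ are free},\ \sigma_\ell(a)\ne\pi(a)\big)=o(n).
\end{equation}
Apply (\ref{eq:count}) with $J_a$ equal to the letter of $\pi(a)$, and put $n_b\equiv|\pi^{-1}(b)|$. Up to errors
that sum to $o(n)$, we have $E\kappa_b\ge\frac34n_b$. Since $\frac34n_b-1\ge\frac12(n_b-1)$ for $n_b\ge2$, we get
$\sum_b(n_b-1)_+=o(n)$. After changing $o(n)$ values, $\pi$ is a matching and still satisfies (\ref{eq:base}).

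Let $E_k$ be the expected number of free heads whose path has exactly $k$ links and for which
$\sigma_\ell(a)\ne\pi_\ell(a)$. Then $E_0=o(n)$. For $k\ge1$, remove the first link $(a_0,\pi(a))$ of the path,
and call the resulting state $\ell^0$. Under $\ell^0$, the path of $a$ has no link, and the path of $a_0$ has
$k-1$ links and ends at $\pi_\ell(a)$. The maps from $(a,\ell)$ to $(a,\ell^0)$ and to $(a_0,\ell^0)$ are
injective, and $\Pr(\ell)\le\Pr(\ell^0)$. So (L2) gives $E_k\le E_0+E_{k-1}+o(n)$. Thus $E_k=o(n)$ for each $k$.
The links of a path lie in distinct letters, so a given head starts a path with at least $k$ links with
probability at most $v^k$. We conclude that
\begin{equation}\label{eq:final}
 E\sum_a\big|e_a-s_\ell(a)\xi_{\pi_\ell(a)}\big|=o(n).
\end{equation}

\step{Step 8: Distortion.}
Condition on $(\ell,O)$. Consider a probe $U$ at letter $t$ whose tails are free, and one of whose paths ends at
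a head $a\notin O$. If $|U|=2$, let $a'$ be the head at the end of the other path. Condition further on
$a\notin O'$ and $a'\in O'$. This event has probability at least $\gamma_0/2$, and it does not affect the error
probability of the decoder.

By (\ref{eq:final}), we may replace the product of the noise signs by $\pm e_a$ or $\pm e_ae_{a'}$, with errors
that sum to $o(n)$ over the probes. Both $W_{t,U}$ and $e_{a'}$ are functions of $(M,M',F,O',N_{O'})$. By
(\ref{eq:mean}), the mean of $e_a$ given these variables is at most $2\|\nu_a-\nu_a^+\|$ in absolute value. By
(\ref{eq:three}), the correlations between the guesses and the true products therefore sum to $o(n)$ in absolute
value. So these guesses are wrong with probability $1/2$, up to a total of $o(n)$. It follows that
$D_{c^s}(\pi)\le D_s+o(1)$ for all $s$. \done

\subsection{Proof of Theorems \ref{thm:main}--\ref{thm:fixed}}
\label{sec:proof-main}

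{\it Proof of Theorem \ref{thm:main}:}
Given $K$, apply Theorem~\ref{thm:perm}, Lemma~\ref{lem:cost} and Theorem~\ref{thm:matching}. The section at the
computable point $(R_X^*,R_Y^*,0,A_0)$ is $(A_1,\dots,A_m)+\lambda K+\R_+^m$. Replacing $\rho_{c^s}$ by
$(\rho_{c^s}-A_s)/\lambda$ for $s\in[m]$ turns it into $K+\R_+^m$. The codes are those of
Section~\ref{sec:proof-direct}.

Conversely, let $K$ be the intersection of a nonempty section with $[-C,C]^m$, where the integer $C$ bounds all
$|\rho_s|$. Then $K$ is compact and convex, and the section equals $K+\R_+^m$. A compact box with computable
endpoints meets $\cR$ exactly when, for every $j$, some code has performance less than the upper corner plus
$1/j$ in every coordinate. This condition is $\Pi^0_2$. \done

\medskip
{\it Proof of Theorem \ref{thm:universal}:}
Enumerate the $\Pi^0_2$ sets of finite digit strings uniformly, by $e\ge1$. Let $C_{e,j}$ be the union of the
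closed cubes of the strings of length $j$ all of whose prefixes lie in the $e$-th set. Let
$K_e\equiv\bigcap_jC_{e,j}$. Every compact $\Pi^0_2$ subset of $[0,1]^m$ is some $K_e$. Define
\[
 K^*\equiv\mathrm{conv}\Big(\{0\}\cup\bigcup_e\{z_e\}\times2^{-e}K_e\Big),\qquad
 K^*_j\equiv\mathrm{conv}\Big(\{0\}\cup\bigcup_{e\le j}\{z_e\}\times2^{-e}C_{e,j}\Big).
\]
The set $K^*$ is compact. It lies within $2^{-j}$ of $K_j^*$ in the maximum norm, and $K_j^*\to K^*$ in Hausdorff
distance. So a rational box meets $K^*$ exactly when its distance from $K_j^*$ is at most $2^{-j}$ for every $j$.
For each $j$ this is a finite disjunction of finite conjunctions of $\Pi^0_2$ conditions. Hence $K^*$ is
$\Pi^0_2$, and we apply Theorem~\ref{thm:main} to it.

At $z_{e'}$, the linear form $2^{1-e}y_1+y_2$ has the value $(2^{-e'}-2^{-e})^2-4^{-e}$. Among the origin and the
points $z_{e'}$, it is minimized only at $z_e$. Its coefficients are positive. Therefore
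\[
 \{y:(z_e,y)\in K^*+\R_+^{m+2}\}=2^{-e}\mathrm{conv}(K_e)+\R_+^m ,
\]
which proves the theorem. \done

\medskip
{\it Proof of Theorem \ref{thm:fixed}:}
The set in the first assertion is $\{e:K_e\neq\emptyset\}$. It is $\Pi^0_2$ by compactness. It is $\Pi^0_2$-hard,
since from a $\Pi^0_2$ sentence we can compute an index of the set that contains all strings if the sentence is
true, and none otherwise.

The region is closed and upward closed. So a point lies outside it exactly when some rational point with strictly
larger coordinates does. If the second assertion failed, the complement of the set above would be recursively
enumerable, contrary to its completeness.

Finally, let $b(k)\ge n(k)$ be computable. A rational point $z$ lies outside $\cR$ exactly when, for some $k$, every
code of length at most $b(k)$ exceeds $z+1/k$ in some coordinate. Only finitely many codes need to be checked for
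each $k$. This contradicts the second assertion. \done

\section{Conclusion}
We have characterized the sections of two-encoder rate-distortion regions, and have shown that one finite source
displays all of them in a given dimension. On these sections, sparse matrices and maximum-likelihood decoding are
optimal, as they are for the problems in \cite{MM}. The difficulty lies in the choice of a matching that precedes the
hashing, and its size has no computable bound.

Our alphabets are very large, and one of our distortion measures depends on both sources. The argument does not cover
binary sources, or the case of exactly one distortion measure for each source. It also describes sections only. We
leave open which convex sets occur as entire regions.

\appendix
\subsection*{Lemmas on Ternary Variables and on the Cube}
For a distribution $p$ on $\Ft$, let $I(p)\equiv I(A;A+\xi)$, where $A$ has law $p$ and $\xi$ is an independent sign.

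\begin{lem}\label{lem:ternary}
For $0\le z\le1/800$,
\[
 \Psi_z(p)\equiv z+\big(\tfrac12-z\big)H(p)-I(p)\ \ge\ \tfrac14\big(\min_cp(c)\big)^3 .
\]
\end{lem}
\begin{IEEEproof}
Let $p_1\le p_2\le p_3$ be the three probabilities, and let $\phi(x)\equiv-x\log x$. We have
$I(p)=\frac12\sum_i\phi(1-p_i)$. So $\Gamma\equiv H(p)-2I(p)$ is a third difference of $\phi$:
\[
 \Gamma=\int_0^{p_1}\!\!\int_0^{p_2}\!\!\int_0^{p_3}\frac{\log e}{(x_1+x_2+x_3)^2}\,dx_3\,dx_2\,dx_1\ \ge\ p_1^3 .
\]
Since $\Psi_z=\frac12\Gamma-z[H(p)-1]$, it suffices to show that $H(p)-1\le200\,\Gamma$ when $H(p)>1$. In that case
$p_2\ge0.1$. Restricting $x_2$ and $x_3$ to $[0,0.1]$ gives
\[
 \Gamma\ge\int_0^{p_1}\log\Big(1+\frac{0.01}{x(x+0.2)}\Big)dx\ge p_1\log\Big(1+\frac{0.01}{p_1}\Big)\ge0.01\,\phi(p_1).
\]
On the other hand, $H(p)-1\le\phi(p_1)+\phi(1-p_1)\le2\phi(p_1)$.
\end{IEEEproof}

Let $(A,B)$ take values in $\Ft^2$, and let $\xi$ be an independent sign. The law of $(A,B)$ is {\em neutral} if $A$ is
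independent of $B+\xi$. It is {\em bijective} if it is uniform on the graph of a bijection.

\begin{lem}\label{lem:dichotomy}
For every $\kappa>0$ there is an $\eta>0$ with the following property. If the posterior of $A$ given $B+\xi$ has expected
distance at most $\eta$ from the flat distributions, then the law of $(A,B)$ is within $\kappa$ of a neutral or a
bijective law.
\end{lem}
\begin{IEEEproof}
The expected distance is continuous in the law, so by compactness it suffices to treat $\eta=0$. If $A$ takes only two
values, all posteriors coincide. Otherwise, let $S_b$ be the set of $a$ with $\Pr(A=a,B=b)>0$. The three sets $S_b$ cover
$\Ft$, but no two of them do. Hence they are distinct singletons. Flatness of the posteriors makes the three probabilities
equal.
\end{IEEEproof}

For a function $g$ on a uniform cube, let $\partial_ig(x)\equiv[g(x)-g(x^i)]/2$, where $x^i$ is $x$ with coordinate $i$
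reversed. The {\em total influence} of $g$ is $\sum_iE(\partial_ig)^2$. The next lemma is a variant of the junta theorems
of Friedgut \cite{Fri} and Bourgain \cite{Bou}.

\begin{lem}\label{lem:junta}
For all $C,\e>0$ there are $\eta>0$ and $k_0$ with the following property. If $g$ has values in $[-1,1]$, has total
influence at most $C$, and satisfies $\Pr(|g|<1)\le\eta$, then $\sum_{S\not\subset J}\widehat g(S)^2\le\e$ for some set $J$
of at most $k_0$ coordinates.
\end{lem}
\begin{IEEEproof}
Let $J\equiv\{i:E(\partial_ig)^2>\kappa\}$, so that $|J|\le C/\kappa$. Let $T$ be the noise operator with correlation
$\theta\equiv3^{-1/2}$. It satisfies $\|Tf\|_2\le\|f\|_{4/3}$ \cite[Chapter 9]{OD}. Bessel's inequality for $g$ under the
product measure with means $\theta x_i$ gives $\sum_i(\partial_iTg(x))^2\le\theta^2/(1-\theta^2)\le1$ at every $x$.

Write $\partial_ig=f_i+f_i'$, where $f_i$ is the part on the edges with $|g|=1$ at both ends. Since $f_i\in\{0,\pm1\}$,
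\[
 E[f_i\,\partial_iTg]\le\|f_i\|_{4/3}\|\partial_ig\|_2\le\|\partial_ig\|_2^{5/2}.
\]
Assign each remaining edge to an end at which $|g|<1$. Two applications of the Cauchy-Schwarz inequality give
$\sum_iE|f_i'\,\partial_iTg|\le2\sqrt{\eta C}$. Summing over $i\notin J$, we obtain
\[
 \sum_S|S\setminus J|\,\theta^{|S|}\widehat g(S)^2\le\kappa^{1/4}C+2\sqrt{\eta C}.
\]
The weight on sets of size greater than $k$ is at most $C/k$. Choose $k$ large, and then $\kappa$ and $\eta$ small.
\end{IEEEproof}

\end{document}
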